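\documentclass[12pt]{amsart}
\usepackage[a4paper, left=26mm, right=26mm, top=28mm, bottom=34mm]{geometry}
\usepackage{amsmath,amssymb,mathtools}
\usepackage[T1]{fontenc}
\usepackage[colorlinks=true]{hyperref}

\theoremstyle{definition}
\newtheorem{thm}{Theorem}[section]
\newtheorem{mainthm}{Theorem}
\renewcommand{\themainthm}{\Alph{mainthm}}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{construction}[thm]{Construction}

\newcommand{\bB}{\mathbb{B}}
\newcommand{\bD}{\mathbb{D}}
\newcommand{\bF}{\mathbb{F}}
\newcommand{\bG}{\mathbb{G}}
\newcommand{\bL}{\mathbb{L}}
\newcommand{\bQ}{\mathbb{Q}}
\newcommand{\bT}{\mathbf{T}}
\newcommand{\bV}{\mathbb{V}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
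\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\fV}{\mathfrak{V}}
\newcommand{\fX}{\mathfrak{X}}
\newcommand{\fY}{\mathfrak{Y}}
\newcommand{\et}{\text{\'{e}t}}
\newcommand{\Fil}{\mathrm{Fil}}
\newcommand{\Lie}{\mathrm{Lie}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\Def}{\mathrm{Def}}
\newcommand{\Spf}{\mathrm{Spf}}
\newcommand{\Ker}{\mathrm{Ker}}
\newcommand{\Fr}{\mathrm{Fr}}
\newcommand{\Ver}{\mathrm{Ver}}
\newcommand{\isom}{\stackrel{\sim}{\to}}

\title[$p$-adic grafting]{$p$-adic grafting and the image of the crystalline realization functor}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We construct a $p$-adic analogue of the grafting of projective structures. Starting from the $F$-isocrystal that uniformizes a modular curve, it produces infinitely many other lifts of the special fiber on which the same $F$-isocrystal has a Hodge filtration. These filtered $F$-isocrystals are \'{e}tale locally isomorphic to the original one, but they do not come from log prismatic $F$-crystals. Hence no local or numerical condition describes the essential image of the crystalline realization functor. For a proper curve with a versal $p$-divisible group of height two, we prove that grafting gives all the lifts that locally come from $p$-divisible groups.
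\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

Let $k$ be an algebraically closed field of characteristic $p$, $W\coloneqq W(k)$, and $K$ a finite extension of $W[1/p]$. For a semi-stable log formal scheme $(\fX,\cM_{\fX})$ over $\cO_{K}$, possibly with horizontal boundary, Inoue \cite{ino} attaches to an analytic log prismatic $F$-crystal a $\bZ_{p}$-local system and a filtered $F$-isocrystal, and proves that they are associated. The two functors are denoted by $T_{\et}$ and $T_{\mathrm{fisoc}}$. In the smooth case, the essential image of $T_{\et}$ is determined in \cite{bs,dlms,gr}.

This paper concerns the essential image of $T_{\mathrm{fisoc}}$. Over a point, it consists of the weakly admissible objects by the theorem of Colmez--Fontaine \cite{cf}. In families, weak admissibility at classical points is insufficient for two known reasons. Admissibility can fail at a non-classical point \cite{har}, and a $\bQ_{p}$-local system need not have a lattice, as the Lubin--Tate local system on $\mathbb{P}^{1}$ shows \cite{dj1}. The Higgs bundle of the latter is unstable. In view of Simpson's existence theorem for variations of Hodge structure \cite{sim}, one may still hope for a criterion made of local conditions and, on a proper base, of conditions on stability and degrees.

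The first goal of this paper is to show that there is no such criterion. We work with the following objects.

\begin{dfn}\label{def of fuchsian}
Let $\fX$ be a smooth proper connected formal curve of genus $g$ over $W$, with the log structure $\cM_{\fX}$ defined by $r$ disjoint sections, where $2g-2+r>0$. Let $(X,D)$ be the pointed special fiber, $X^{\circ}\coloneqq X\setminus D$, and $\fX^{\circ}\subset \fX$ the corresponding open subset. A filtered $F$-isocrystal $(\cE,\Fil)$ on $(\fX,\cM_{\fX})$ is called \emph{Fuchsian} if the following conditions hold.
\begin{enumerate}
\item Its restriction to $\fX^{\circ}$ is the filtered Dieudonn\'{e} isocrystal of a $p$-divisible group $\cG$ of height $2$ and dimension $1$.
\item The Kodaira--Spencer map $T_{\fX^{\circ}}\to \Lie(\cG)\otimes \Lie(\cG^{\vee})$ is an isomorphism, and so is the logarithmic Kodaira--Spencer map of $(\cE,\Fil)$ on $\fX_{\eta}$.
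\item The set $S\subset X^{\circ}$ of supersingular points is finite and non-empty. On $U\coloneqq X^{\circ}\setminus S$, let $\Lambda$ be the tensor product of the cocharacter groups of the multiplicative parts of $\cG$ and $\cG^{\vee}$. Then $\Lambda$ extends to a lisse $\bZ_{p}$-sheaf on $X\setminus S$, and the isomorphism $\Lambda\otimes \cO_{U}\cong T_{U}$ given by (2) extends to $\Lambda\otimes \cO_{X\setminus S}\cong T_{X}(-D)|_{X\setminus S}$.
\end{enumerate}
The Frobenius of $\Lambda\otimes \cO$ extends to a $p$-linear operator $\Phi$ on $T_{X}(-D)$ (see Section \ref{section setup}). Let $\rho$ denote the dimension of the largest subspace of $H^{1}(X,T_{X}(-D))$ on which $\Phi$ is bijective.
\end{dfn}

When $D=\emptyset$, the definition only asks that the Kodaira--Spencer map of $\cG$ be an isomorphism. The universal elliptic curve over $X_{1}(N)$ is Fuchsian for $N\geq 5$ prime to $p$, and then $\rho$ is the rank of the ordinary part of $S_{4}(\Gamma_{1}(N))$. For every $p$, it is positive for some $N$ (Proposition \ref{modular curves}).

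Let $\Def(X,D)$ be the deformation space of $(X,D)$. It is formally smooth of relative dimension $3g-3+r$ over $W$.

\begin{mainthm}[see Proposition \ref{closed immersion}, Proposition \ref{grafted filtration}, and Theorem \ref{no lattice}]\label{main thm grafting}
Let $(\cE,\Fil)$ be Fuchsian. There exist a formal torus $\bT\cong \widehat{\bG}_{m}^{\rho}$ over $W$ and a closed immersion
\[
\tau\colon \bT\hookrightarrow \Def(X,D)
\]
sending the origin to $\fX$, with the following property. For every torsion point $\gamma\in \bT(\cO_{K})$, the evaluation of $\cE$ on the lift $\fX_{\gamma}\coloneqq \tau(\gamma)$ has a filtration $\Fil_{\gamma}$ such that:
\begin{enumerate}
\item \'{e}tale locally on $X$, the pair $(\fX_{\gamma},\Fil_{\gamma})$ is isomorphic to $(\fX_{\cO_{K}},\Fil)$ by an isomorphism that is the identity on $(X,\cE)$;
\item if $\gamma\neq 0$, then $(\cE,\Fil_{\gamma})$ is not associated with any $\bZ_{p}$-local system, even after restricting to $\fX_{\gamma}^{\circ}$ and enlarging $K$. In particular, it is not in the essential image of $T_{\mathrm{fisoc}}$.
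\end{enumerate}
\end{mainthm}

We call $(\fX_{\gamma},\Fil_{\gamma})$ the \emph{grafting} of $\fX$ along $\gamma$. By (1), its Kodaira--Spencer map is an isomorphism. Thus its Higgs bundle is stable and its Hodge bundles have the same degrees as the original ones. It also has the same $F$-isocrystal and the same local properties. None of these data detects the essential image. When $\rho=3g-3+r$, the curves $\fX_{\gamma}$ are Zariski dense in the moduli space of pointed curves.

\begin{cor}\label{no descent}
For every prime $p$, there is a smooth affine formal curve over $W[\zeta_{p}]$ on which \'{e}tale descent fails for the isogeny category of each of the following: $p$-divisible groups, prismatic $F$-crystals, analytic prismatic $F$-crystals, and crystalline $\bZ_{p}$-local systems.
\end{cor}

The next goal is a converse, valid in arbitrary ramification.

\begin{mainthm}[see Subsection \ref{subsection classification}]\label{main thm classification}
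Let $(\cE,\Fil)$ be Fuchsian with $D=\emptyset$. Let $\fY$ be a lift of $X$ over $\cO_{K}$ and $\Fil'$ be a filtration on the evaluation of $\cE$ on $\fY$.
\begin{enumerate}
\item $(\cE,\Fil')$ comes from a $p$-divisible group \'{e}tale locally on $\fY$ if and only if $(\fY,\Fil')\cong (\fX_{\gamma},\Fil_{\gamma})$ for a torsion point $\gamma\in \bT(\cO_{K})$. The point $\gamma$ is unique.
\item $(\cE,\Fil')$ comes from a $p$-divisible group on $\fY$ if and only if $(\fY,\Fil')\cong (\fX_{\cO_{K}},\Fil)$.
\end{enumerate}
\end{mainthm}

\begin{rem}
The terminology comes from Goldman's theorem \cite{gol}: the complex projective structures with a given Fuchsian holonomy are obtained from the uniformizing one by grafting along multicurves. In our setting, the $F$-isocrystal replaces the holonomy, torsion points of $\bT$ replace multicurves, and the identity $\log\zeta=0$ replaces $e^{2\pi i}=1$.
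\end{rem}

\begin{rem}
The closest earlier work is Mochizuki's theory of ordinary curves \cite{moc}. For odd $p$, it equips a general pointed curve with a canonical lift and a uniformizing $p$-divisible group defined up to sign. The operator $\Phi$ is taken from there, and $\rho=3g-3+r$ is his ordinariness condition. Under that condition, he constructs multiplicative coordinates on $\Def(X,D)$. We expect $\tau$ to agree with them, but we neither prove nor use this. Rigidity of versal $p$-divisible groups on curves (Lemma \ref{versality}) appears in \cite{moc,xia}. Our local input is also classical: multiplying a Serre--Tate parameter by a root of unity gives an isogenous lift \cite{mes,kat}. What we add is the global construction of $\Fil_{\gamma}$, the absence of lattices, and the classification.
\end{rem}

\begin{rem}
We do not obtain a description of the essential image of $T_{\mathrm{fisoc}}$ in general, and we do not address the question of \cite{ino} on the essential image of $T_{\et}$. Theorem \ref{main thm classification} is proved only without boundary. We also do not know whether $\cE$ has, on some further lift, a filtration with invertible Kodaira--Spencer map that does not locally come from a $p$-divisible group.
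\end{rem}

The paper is organized as follows. In Section \ref{section setup}, we define the torus $\bT$. In Section \ref{section lifts}, we turn roots of unity into infinitesimal automorphisms of the ordinary locus. In Section \ref{section lattices}, we study lattices in rational Tate modules: they can be sheared on the ordinary locus, and they are unique up to scaling near a supersingular point. In Section \ref{section grafting}, we prove the main theorems. The appendix treats modular curves.

\subsection*{Notation and conventions}\noindent

\begin{itemize}
\item A \emph{base ring} $A$ is either $\cO_{K}$ or an Artin local $W$-algebra with residue field $k$. Let $\mu(A)$ be the group of $p$-power roots of unity in $A$, written additively. It is killed by a power of $p$, and it equals $1+\mathfrak{m}_{A}$ when $A$ is Artinian. We fix a uniformizer $\pi$ of $\cO_{K}$.
\item Lifts of curves are smooth over $A$. Isomorphisms of lifts induce the identity on the fiber over $k$.
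\item Schemes \'{e}tale over $X$ are quasi-compact. For such a scheme $V$ and a lift $\fY$ of $X$, the induced lift of $V$ is denoted by $\fY_{V}$.
\item By Dwork's trick (see \cite[Section 3]{ino}), we regard $\cE$ as an $F$-isocrystal on the log special fiber. It can be evaluated on each lift $\fY$ over $\cO_{K}$, functorially in isomorphisms of lifts. The resulting vector bundle with connection on $\fY_{\eta}$ is denoted by $E_{\fY}$.
\item A \emph{quasi-isogeny} between $p$-divisible groups on a $p$-adic formal scheme is an invertible element of $\Hom\otimes \bQ$. Thus a single power of $p$ clears its denominator on the whole formal scheme.
\item The reduction of $\cG$ to $X^{\circ}$ is denoted by $G$.
\end{itemize}

\section{Setups for Fuchsian filtered \texorpdfstring{$F$}{F}-isocrystals}\label{section setup}

From now on, we fix a Fuchsian $(\cE,\Fil)$ and keep the notation of Definition \ref{def of fuchsian}. Let $j\colon U\to X$ be the inclusion, and let $\cF$ be the extension by zero of $\Lambda$ from $X\setminus S$ to $X$.

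On $X^{\circ}$, define $\Phi$ as the tensor product of the $p$-operations of $\Lie(G)$ and $\Lie(G^{\vee})$. It vanishes at $S$, and on $U$ it is the Frobenius of $\Lambda\otimes \cO_{U}$. By Definition \ref{def of fuchsian}(3), it extends to $T_{X}(-D)$.

\begin{lem}\label{cohomology}
The $\bZ_{p}$-module $\Gamma\coloneqq \varprojlim_{n} H^{1}(X,\cF/p^{n})$ is free of rank $\rho$, and $\Gamma/p^{n}=H^{1}(X,\cF/p^{n})$. Moreover:
\begin{enumerate}
\item the map $\Gamma\otimes k\to H^{1}(X,T_{X}(-D))$ is injective;
\item the map $H^{1}(X,\cF/p^{n})\to H^{1}(X^{\circ},\cF/p^{n})$ is injective;
\item the map $\varprojlim_{n} H^{1}(X,j_{!}\Lambda/p^{n})\to \Gamma$ is surjective.
\end{enumerate}
\end{lem}

\begin{proof}
There is an exact sequence of \'{e}tale sheaves
\[
0\to \cF/p\to T_{X}(-D)\xrightarrow{1-\Phi} T_{X}(-D)\to 0.
\]
Away from $S$, this is the Artin--Schreier sequence. At a point of $S$, the map $1-\Phi$ has the form $v\mapsto v-cv^{p}$ with $c$ in the maximal ideal, so it is bijective on the stalk by Hensel's lemma.

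We have $H^{0}(X,T_{X}(-D))=0$, and $1-\Phi$ is surjective on $H^{1}$ because $k$ is algebraically closed. Hence $\cF/p$ has cohomology only in degree one, equal to $H^{1}(X,T_{X}(-D))^{\Phi=1}$. This group is an $\bF_{p}$-form of the largest subspace on which $\Phi$ is bijective. The first assertions and (1) follow by d\'{e}vissage.

Since $\cF/p^{n}$ is lisse near $D$, it is the direct image of its restriction to $X^{\circ}$. So (2) follows from the Leray spectral sequence. The quotient of $\cF/p^{n}$ by $j_{!}\Lambda/p^{n}$ is a finite skyscraper sheaf. Hence the map in (3) is an inverse limit of surjections of finite groups.
\end{proof}

\begin{dfn}\label{def of torus}
Let $\bT\coloneqq \Gamma\otimes_{\bZ_{p}} \widehat{\bG}_{m}$. For a base ring $A$, put
\[
\cA_{A}\coloneqq j_{!}(\Lambda\otimes \mu(A)).
\]
We fix a linear section of the map in Lemma \ref{cohomology}(3). It induces a map
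\[
s\colon \Gamma\otimes \mu(A)\to H^{1}(X,\cA_{A})
\]
that is functorial in $A$. The source is $\bT(A)$ if $A$ is Artinian, and it is the torsion subgroup of $\bT(\cO_{K})$ if $A=\cO_{K}$.
\end{dfn}

If $V\to X$ is \'{e}tale and connected and its image is not contained in $U$, then $\cA_{A}(V)=0$. If $D=\emptyset$, then $s$ is bijective for $A=\cO_{K}$, because $\mu(\cO_{K})$ is finite cyclic.

\section{Lifts of \texorpdfstring{$p$}{p}-divisible groups}\label{section lifts}

\subsection{Versality and Dieudonn\'{e} theory}

We use freely that a homomorphism between lifts of $p$-divisible groups is determined by its reduction.

\begin{lem}\label{versality}
Let $V\to X^{\circ}$ be \'{e}tale, $\fV$ a lift of $V$ over a base ring $A$, and $\cH$ a lift of $G|_{V}$ to $\fV$. There is a unique isomorphism of lifts $\phi\colon \fV\isom (\fX_{A})_{V}$ such that $\phi^{*}\cG$ and $\cH$ are isomorphic as lifts of $G|_{V}$.
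\end{lem}

\begin{proof}
By uniqueness, we may assume that $V$ is affine and $A$ is Artinian. We argue by induction along an ideal $I\subset A$ killed by $\mathfrak{m}_{A}$. The extensions to $A$ of the isomorphism over $A/I$ form a torsor under $T_{V}\otimes I$. The extensions of the $p$-divisible group form a torsor under $\Lie(G)\otimes \Lie(G^{\vee})\otimes I$ \cite{ill}. The map $\phi\mapsto \phi^{*}\cG$ is equivariant for the Kodaira--Spencer map, and so it is bijective.
\end{proof}

Let $\fV$ be a smooth affine formal curve over $\cO_{K}$ with special fiber $V$. For a $p$-divisible group $\cH$ on $\fV$, let $\bD(\cH)$ be its contravariant filtered Dieudonn\'{e} isocrystal, so that $\Fil^{1}=\omega_{\cH}[1/p]$. Let $T(\cH)$ be its Tate module on $\fV_{\eta}$. We recall the following facts.

\begin{prop}\label{recall}\noindent
\begin{enumerate}
\item The Dieudonn\'{e} functor on $V$ is fully faithful.
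\item A quasi-isogeny between the special fibers of $\cH$ and $\cH'$ lifts to a quasi-isogeny over $\fV$ if and only if it respects the filtrations of $\bD(\cH)$ and $\bD(\cH')$.
\item A quasi-isogeny $\cH\to \cH'$ identifying $T(\cH)$ with $T(\cH')$ is an isomorphism.
\item $T(\cH)^{\vee}$ is associated with $\bD(\cH)$, functorially in $\cH$. If a local system $\bL$ is associated with a filtered $F$-isocrystal $\cE'$, then
\[
\bL[1/p]=\bB_{\mathrm{crys}}(\cE')^{\varphi=1}\cap \Fil^{0}\bB_{\mathrm{dR}}(\cE').
\]
\end{enumerate}
\end{prop}

\begin{proof}
(1) is proved in \cite{dj2}. For (2), a $p$-power multiple of the quasi-isogeny lifts modulo $p^{2}$ by Drinfeld's rigidity lemma \cite[\S 1]{kat}. It then lifts to $\fV$ exactly when it respects the Hodge filtrations, by Grothendieck--Messing theory \cite{mes}. For (3), let $f$ be the quasi-isogeny and suppose that $p^{n}f$ is a homomorphism. It kills $\cH[p^{n}]$ on the generic fiber, hence everywhere by flatness. So $f$ is a homomorphism, and so is $f^{-1}$. The first part of (4) is the crystalline comparison theorem for $p$-divisible groups; see \cite{alb,dlms}. The second part follows from $\bB_{\mathrm{crys}}^{\varphi=1}\cap \bB_{\mathrm{dR}}^{+}=\bQ_{p}$.
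\end{proof}

\subsection{Twisting by roots of unity}

\begin{construction}\label{twist}
Let $V\to U$ be \'{e}tale, $\fV$ a lift of $V$ over a base ring $A$, and $\cH$ a lift of $G|_{V}$ to $\fV$. Consider the connected--\'{e}tale sequence
\[
0\to \cH^{0}\to \cH\to \cH^{\et}\to 0,
\]
and write the last map as $x\mapsto \bar{x}$. Choose $n$ such that $p^{n}$ kills $\mu(A)$. The group scheme of homomorphisms $\cH^{\et}[p^{n}]\to \cH^{0}[p^{n}]$ is $\Lambda\otimes \mu_{p^{n}}$. Hence a section $\zeta\in \cA_{A}(V)$ defines a homomorphism
\[
h_{\zeta}\colon \cH^{\et}[p^{n}]\to \cH^{0}[p^{n}].
\]
It vanishes on $V$ because $\mu_{p^{n}}(k)$ is trivial. Put
\begin{align*}
\widetilde{\cH}&\coloneqq \{(x,y)\in \cH\times \cH^{\et}\mid \bar{x}=p^{n}y\},\\
C_{\zeta}&\coloneqq \{(h_{\zeta}(y),y)\mid y\in \cH^{\et}[p^{n}]\},\\
\cH^{\zeta}&\coloneqq \widetilde{\cH}/C_{\zeta}.
\end{align*}
The group $\widetilde{\cH}$ is an extension of $\cH^{\et}$ by $\cH^{0}$, and $C_{\zeta}$ is a finite \'{e}tale subgroup. We have $\widetilde{\cH}/C_{0}=\cH$, and $C_{\zeta}$ coincides with $C_{0}$ on $V$. Therefore $\cH^{\zeta}$ is a lift of $G|_{V}$, and the diagram $\cH\leftarrow \widetilde{\cH}\to \cH^{\zeta}$ is a quasi-isogeny lifting the identity.

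The result does not depend on $n$: for $n'\geq n$, the quotient of the group $\widetilde{\cH}$ of level $n'$ by $0\times \cH^{\et}[p^{n'-n}]$ is the one of level $n$, compatibly with $C_{\zeta}$. The construction commutes with pullback along isomorphisms of lifts of $V$.
\end{construction}

\begin{lem}\label{additivity}
We have $(\cH^{\zeta})^{\zeta'}\cong \cH^{\zeta+\zeta'}$ as lifts of $G|_{V}$.
\end{lem}

\begin{proof}
Write $[x,y]$ for the image of $(x,y)$ in $\cH^{\zeta}$. The connected--\'{e}tale sequence of $\cH^{\zeta}$ is given by $x\mapsto [x,0]$ and $[x,y]\mapsto p^{n}y$. The map $(x,y)\mapsto ([x,y],y)$ is an isomorphism $\widetilde{\cH}\isom \widetilde{\cH^{\zeta}}$ of extensions. If $p^{n}y=0$, then $[x,y]=[x-h_{\zeta}(y),0]$. Hence the inverse image of $C_{\zeta'}$ is $C_{\zeta+\zeta'}$.
\end{proof}

By Lemma \ref{versality}, there is a unique automorphism $\sigma_{\zeta}$ of the lift $(\fX_{A})_{V}$ such that $\sigma_{\zeta}^{*}\cG\cong \cG^{\zeta}$.

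\begin{prop}\label{action}
The assignment $\zeta\mapsto \sigma_{\zeta}$ defines a homomorphism from $\cA_{A}$ to the sheaf on $X_{\et}$ of automorphisms of the pointed lift $\fX_{A}$. It is functorial in $A$. For $A=k[\epsilon]/(\epsilon^{2})$, it is, up to sign, the natural map $j_{!}(\Lambda\otimes k)\to T_{X}(-D)$.
\end{prop}

\begin{proof}
Over $U$, Lemma \ref{additivity} gives
\[
(\sigma_{\zeta}\sigma_{\zeta'})^{*}\cG\cong \sigma_{\zeta'}^{*}(\cG^{\zeta})\cong (\sigma_{\zeta'}^{*}\cG)^{\zeta}\cong \cG^{\zeta+\zeta'}.
\]
So $\sigma_{\zeta}\sigma_{\zeta'}=\sigma_{\zeta+\zeta'}$ by Lemma \ref{versality}. On a connected $V$ not lying over $U$, the only section is zero, and we send it to the identity. Functoriality in $A$ is clear.

Let $A=k[\epsilon]/(\epsilon^{2})$, and let $x$ be a closed point of $V$ lying over $U$. Under the Kodaira--Spencer map, the value at $x$ of the vector field $\sigma_{\zeta}$ is the class of the first-order deformation $(G_{x}\otimes A)^{\zeta}$. By construction, this deformation has Serre--Tate parameter $\zeta(x)\in \Lambda_{x}\otimes (1+\epsilon k)$, up to a universal sign. The last assertion is thus the compatibility of Serre--Tate parameters with the Kodaira--Spencer map \cite[Main Theorem 3.7.1]{kat}.
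\end{proof}

\section{Lattices in rational Tate modules}\label{section lattices}

In this section, $V\to X^{\circ}$ is \'{e}tale and connected, $\fV$ is a lift of $V$ over $\cO_{K}$, and $\cH$ is a lift of $G|_{V}$. Put $T\coloneqq T(\cH)$ and $\bV\coloneqq T[1/p]$. A \emph{lattice} in $\bV$ is a $\bZ_{p}$-local system $T'\subset \bV$ with $T'[1/p]=\bV$. Note that $\fV_{\eta}$ is geometrically connected over $K$.

\subsection{The ordinary locus}

Suppose that $V$ lies over $U$. Put $T^{0}\coloneqq T(\cH^{0})$ and $T^{\et}\coloneqq T(\cH^{\et})$, and define $\bV^{0}$ and $\bV^{\et}$ by inverting $p$. We call a lattice $T'$ \emph{normalized} if $T'\cap \bV^{0}=T^{0}$ and the image of $T'$ in $\bV^{\et}$ is $T^{\et}$.

\begin{lem}\label{ordinary lattices}
We have $\Hom(T^{\et},\bV^{0}/T^{0})=\cA_{\cO_{K}}(V)$. The map $\zeta\mapsto T(\cH^{\zeta})$ is a bijection from this group to the set of normalized lattices in $\bV$.
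\end{lem}

\begin{proof}
The left-hand side is the union over $n$ of the groups of sections of $\Lambda\otimes \mu_{p^{n}}$ on $\fV_{\eta}$. We compute these on a connected finite \'{e}tale cover of $V$ trivializing $\Lambda/p^{n}$. The generic fiber of its lift is geometrically connected, so every root of unity on it belongs to $K$. This proves the first assertion.

For a homomorphism $\zeta\colon T^{\et}\to \bV^{0}/T^{0}$, put
\[
T_{\zeta}\coloneqq \{v+w\mid v\in T,\ w\in \bV^{0},\ w\equiv \zeta(\bar{v}) \bmod T^{0}\}.
\]
Then $\zeta\mapsto T_{\zeta}$ is a bijection onto the set of normalized lattices. Indeed, a normalized lattice is the same as a lift of the inclusion $T^{\et}\to \bV^{\et}$ to $\bV/T^{0}$.

It remains to see that $T(\cH^{\zeta})=T_{\zeta}$. Under $\bV\to \widetilde{\cH}_{\eta}$, an element $v\in T$ maps to $(0,p^{-n}\bar{v})$ and an element $w\in \bV^{0}$ maps to $(w,0)$. Hence the inverse image of $C_{\zeta}$ is $T_{\zeta}$.
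\end{proof}

\subsection{Supersingular points}

\begin{lem}\label{supersingular lattices}
If $V$ has a point above $S$, then every lattice in $\bV$ is equal to $p^{c}T$ for some $c\in \bZ$.
\end{lem}

\begin{proof}
After scaling, we may assume that the lattice is contained in $T$ but not in $pT$. If it is not $T$, then its image in $T/p$ is a local subsystem of rank one. We show that there is no such subsystem on the residue disc of a point above $S$.

Let $B=\cO_{K}[[t]]$ be the completed local ring at this point. Over $B$, the group $\cH$ comes from a one-dimensional formal group with a coordinate $Z$. By Weierstrass preparation, $[p](Z)$ is a unit multiple of $ZP(Z)$, where $P\in B[Z]$ is distinguished of degree $p^{2}-1$ and $P(0)\in pB^{\times}$. Since the Hasse invariant is non-zero in $k[[t]]$, we have
\[
P\equiv Z^{p-1}P_{1} \pmod{\pi},\qquad P_{1}(0)\neq 0 \ \text{in } k[[t]].
\]

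A subsystem of rank one gives a factorization $P=QR$ into monic polynomials over the ring of analytic functions on the open disc. At each point, the roots of $Q$ are the non-zero elements of a group of order $p$. The coefficients of $Q$ and $R$ are bounded by $1$, so they belong to $B$. Thus $Q$ and $R$ are distinguished of positive degree. As $B$ is factorial and $Q(0)R(0)\in pB^{\times}$, we get
\[
Q(0)\in \pi^{a}B^{\times},\qquad R(0)\in \pi^{b}B^{\times},\qquad a,b>0.
\]
At each point, the roots of $Q$ generate the same subgroup, so they have the same absolute value. This value is $|\pi|^{a/(p-1)}$. Hence the non-leading coefficients of $Q$ have supremum norm less than $1$, which means $Q\equiv Z^{p-1} \pmod{\pi}$. It follows that $R(0)\equiv P_{1}(0)\not\equiv 0 \pmod{\pi}$. This contradicts $b>0$.
\end{proof}

\begin{cor}\label{isogenous lifts}
Let $V$ be affine, and let $\cH'$ be another lift of $G|_{V}$ to $\fV$. Suppose that the identity of $G|_{V}$ lifts to a quasi-isogeny $\cH\to \cH'$. Then $\cH'\cong \cH^{\zeta}$ as lifts for a unique $\zeta\in \cA_{\cO_{K}}(V)$. When $V$ has a point above $S$, this means $\cH'\cong \cH$.
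\end{cor}

\begin{proof}
Above $U$, the quasi-isogeny is an isomorphism on connected and \'{e}tale parts, since these lift uniquely. So $T(\cH')$ is normalized there. If $V$ lies over $U$, we apply Lemma \ref{ordinary lattices}. Otherwise $T(\cH')=p^{c}T$ by Lemma \ref{supersingular lattices}, and $c=0$ by normalization. In both cases, we conclude by Proposition \ref{recall}(3).
\end{proof}

\section{Grafting and the crystalline realization functor}\label{section grafting}

\subsection{The grafting construction}

\begin{construction}\label{grafting}
Let $A$ be a base ring and $\cP$ an $\cA_{A}$-torsor on $X_{\et}$. We twist the structure sheaf of $\fX_{A}$ by $\cP$ through the action in Proposition \ref{action}. Since a nilpotent thickening of a scheme in the category of algebraic spaces is a scheme, this gives a lift $\fX_{\cP}$ of $(X,D)$.

Each section $a\in \cP(V)$ defines an isomorphism of lifts
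\[
\phi_{a}\colon (\fX_{\cP})_{V}\isom (\fX_{A})_{V},\qquad \phi_{a+\zeta}=\sigma_{\zeta}\circ \phi_{a}.
\]
When $V$ lies over $X^{\circ}$, we put $\cG_{a}\coloneqq \phi_{a}^{*}\cG$. Then $\cG_{a+\zeta}\cong \cG_{a}^{\zeta}$. For $\gamma\in \Gamma\otimes \mu(A)$, let $\fX_{\gamma}$ be the lift obtained from a torsor of class $s(\gamma)$.
\end{construction}

\begin{prop}\label{closed immersion}
The assignment $\gamma\mapsto \fX_{\gamma}$ on Artinian base rings defines a closed immersion $\tau\colon \bT\to \Def(X,D)$. For a torsion point $\gamma\in \bT(\cO_{K})$, we have $\tau(\gamma)=\fX_{\gamma}$. If $\rho=3g-3+r$, then these curves, for varying $K$, are Zariski dense in the moduli space of pointed curves.
\end{prop}

\begin{proof}
The construction is functorial in $A$. This gives both the morphism $\tau$ and the second assertion. By Proposition \ref{action}, the tangent map of $\tau$ is, up to sign, the injection in Lemma \ref{cohomology}(1). So $\tau$ is a closed immersion, and it is an isomorphism if $\rho=3g-3+r$. A function on $\widehat{\bG}_{m}^{\rho}$ vanishing at all torsion points is zero, by Weierstrass preparation and induction on $\rho$. This proves the density.
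\end{proof}

In the rest of this subsection and in the next one, $\gamma\in \bT(\cO_{K})$ is a torsion point and $\cP$ is a torsor of class $s(\gamma)$.

\begin{prop}\label{grafted filtration}
There is a unique filtration $\Fil_{\gamma}$ on $E_{\fX_{\gamma}}$ that corresponds to $\Fil$ under every $\phi_{a}$. The local systems $T(\cG_{a})[1/p]$ glue to a $\bQ_{p}$-local system $\bV_{\gamma}$ on $\fX^{\circ}_{\gamma,\eta}$. If $(\cE,\Fil_{\gamma})|_{\fX_{\gamma}^{\circ}}$ is associated with a $\bZ_{p}$-local system, then $\bV_{\gamma}$ has a lattice.
\end{prop}

\begin{proof}
Let $V$ be connected and affine, $a\in \cP(V)$, and $\zeta\in \cA_{\cO_{K}}(V)$. If $V$ does not lie over $U$, then $\zeta=0$. Otherwise, Construction \ref{twist} gives a quasi-isogeny $\cG_{a}\to \cG_{a+\zeta}$ lifting the identity of $G|_{V}$. By Proposition \ref{recall}(2), $\phi_{a}$ and $\phi_{a+\zeta}$ induce the same filtration on $E_{\fX_{\gamma}}$ over $V$. So these filtrations descend.

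The quasi-isogenies satisfy the cocycle condition, since they all lift the identity. Hence the rational Tate modules descend. Finally, Proposition \ref{recall}(4) identifies $\bV_{\gamma}^{\vee}$ with $\bB_{\mathrm{crys}}(\cE)^{\varphi=1}\cap \Fil_{\gamma}^{0}\bB_{\mathrm{dR}}(\cE)$. Thus $\bV_{\gamma}^{\vee}\cong \bL[1/p]$ for any associated $\bZ_{p}$-local system $\bL$.
\end{proof}

This proves Theorem \ref{main thm grafting}(1).

\subsection{The proof of the non-existence part of Theorem \ref{main thm grafting}}

\begin{thm}\label{no lattice}
If $\bV_{\gamma}$ has a lattice, then $\gamma=0$.
\end{thm}

\begin{proof}
Let $T'$ be a lattice. For a local section $a$ of $\cP$, put $T_{a}\coloneqq T(\cG_{a})\subset \bV_{\gamma}$. Over $U$, the local systems $T_{a}^{0}$ and $T_{a}^{\et}$ do not depend on $a$, by Lemma \ref{ordinary lattices}. They glue to lattices $T^{0}$ and $T^{\et}$ in a rank one subsystem $\bV^{0}\subset \bV_{\gamma}$ and in the quotient $\bV^{\et}$. The generic fiber of $(\fX_{\gamma})_{U}$ is connected. Hence there are integers $b$ and $c$ such that
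\[
T'\cap \bV^{0}=p^{b}T^{0},\qquad \mathrm{Im}(T'\to \bV^{\et})=p^{c}T^{\et}.
\]

Let $x\in S$, and choose a connected \'{e}tale neighborhood $V\to X^{\circ}$ of $x$ with a section $a\in \cP(V)$. By Lemma \ref{supersingular lattices}, we have $T'=p^{c_{x}}T_{a}$ over $V$ for some integer $c_{x}$. Restricting to the part above $U$, we obtain $b=c=c_{x}$. Since $S$ is non-empty, we may rescale $T'$ so that $b=c=0$. Then $c_{x}=0$ for every $x\in S$.

We claim that, \'{e}tale locally on $X^{\circ}$, there is exactly one section $a$ of $\cP$ with $T_{a}=T'$. Near $S$, we have just seen its existence, and it is unique because $\cA_{\cO_{K}}(V)=0$. Over $U$, the lattice $T'$ is normalized, so the claim follows from Lemma \ref{ordinary lattices} and $\cG_{a+\zeta}\cong \cG_{a}^{\zeta}$.

These sections glue, and so $\cP$ is trivial on $X^{\circ}$. On $X^{\circ}$, we have $\cA_{\cO_{K}}=\cF\otimes \mu(\cO_{K})$, and the class of $\cP$ is the restriction of
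\[
\gamma\in \Gamma\otimes \mu(\cO_{K})=H^{1}(X,\cF\otimes \mu(\cO_{K})).
\]
By Lemma \ref{cohomology}(2), we conclude that $\gamma=0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main thm grafting}(2)]
A non-zero $\gamma$ remains non-zero over every finite extension of $K$. Hence the first assertion follows from Proposition \ref{grafted filtration} and Theorem \ref{no lattice}. By \cite{ino}, every object in the essential image of $T_{\mathrm{fisoc}}$ is associated with a $\bZ_{p}$-local system. This gives the second assertion.
\end{proof}

\begin{proof}[Proof of Corollary \ref{no descent}]
Take a modular curve with $\rho>0$ (Proposition \ref{modular curves}) and a point $\gamma\in \bT(W[\zeta_{p}])$ of order $p$. The groups $\cG_{a}$ form a descent datum up to isogeny on the affine curve $\fX_{\gamma}^{\circ}$. Their prismatic Dieudonn\'{e} crystals \cite{alb} and their Tate modules give descent data in the other three categories. If one of these were effective, its \'{e}tale realization would give a lattice in $\bV_{\gamma}$ or in its dual. This contradicts Theorem \ref{no lattice}.
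\end{proof}

\subsection{The proof of Theorem \ref{main thm classification}}\label{subsection classification}

In this subsection, we assume $D=\emptyset$. We write $\Fr$ and $\Ver$ for the Frobenius and Verschiebung isogenies.

\begin{lem}\label{isogenies in char p}
Let $V\to X$ be \'{e}tale and connected. Every quasi-isogeny with source $G|_{V}$ is isomorphic to $p^{c}\Fr^{m}\colon G\to G^{(p^{m})}$ for some $c\in \bZ$ and $m\geq 0$.
\end{lem}

\begin{proof}
After scaling, we have an isogeny whose kernel $N$ does not contain $G[p]$. As $N$ is flat, it suffices to determine it over the generic point of $V$, where $G$ is ordinary. Its connected part is $\Ker(\Fr^{m})$ for some $m\geq 0$. Suppose that $N$ is not connected. Then its image in $G^{(p^{m})}$ contains an \'{e}tale subgroup $C$ of order $p$.

If $m=0$, then $G\cong (G/C)^{(p)}$. So the Kodaira--Spencer map of $G$ vanishes, which is absurd. If $m\geq 1$, then $\Fr^{m}(G[p])$ is also \'{e}tale of order $p$. Over a field, an ordinary group of height $2$ and dimension $1$ has at most one such subgroup. Hence $\Fr^{m}(G[p])=C$ and $G[p]\subset N$, which is again absurd.
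\end{proof}

\begin{proof}[Proof of Theorem \ref{main thm classification}]
Assertion (2) follows from (1) and Theorem \ref{main thm grafting}(2). In (1), the ``if'' part is Proposition \ref{grafted filtration}, and the uniqueness is Proposition \ref{closed immersion}.

For the ``only if'' part, we may enlarge $K$. Indeed, $\tau$ is a closed immersion, so a point $\gamma$ with $\tau(\gamma)=\fY$ is defined over the original field, and equality of filtrations can be checked after an extension.

Choose finitely many connected affine $V_{i}$ forming an \'{e}tale covering of $X$, and $p$-divisible groups $\cH_{i}$ on $\fY_{V_{i}}$ with $\bD(\cH_{i})\cong (\cE,\Fil')$. By Proposition \ref{recall}(1) and Lemma \ref{isogenies in char p}, the special fiber of $\cH_{i}$ is $G^{(p^{m_{i}})}$ for some $m_{i}\geq 0$. After scaling, the isomorphism of $F$-isocrystals is induced by
\[
\Ver^{m_{i}}\colon G^{(p^{m_{i}})}\to G.
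\]
By Proposition \ref{recall}(2), we obtain quasi-isogenies $\cH_{i}\to \cH_{i'}$ on the overlaps. Over $U$, they are isomorphisms on connected parts, because this holds for $\Ver$.

\emph{Step 1: $m_{i}=0$ if $V_{i}$ has a point above $S$.}
Put $L\coloneqq \Fil'^{1}E_{\fY}$. The line bundles $\omega_{\cH_{i}}$ are lattices in $L$. They agree on the parts of the overlaps above $U$, which are dense in the special fiber. Hence they agree on the whole overlaps, and they glue to a line bundle $\omega$ on $\fY$. For the same reason, the Hasse invariants glue to a section of $\omega^{p-1}|_{X}$.

Let $n_{x}\geq 1$ be the order of the Hasse invariant of $G$ at $x\in S$. Let $m_{x}\coloneqq m_{i}$ for a chart $V_{i}$ having a point above $x$. The Hasse invariant of $G^{(p^{m})}$ is the $p^{m}$-th power of that of $G$. Therefore
\[
(p-1)\deg L=\sum_{x\in S}p^{m_{x}}n_{x}.
\]
A vector bundle with a connection on a proper curve in characteristic zero has degree zero. So the Hodge bundle of $\cG$ has degree $g-1$ by Definition \ref{def of fuchsian}(2), and
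\[
(p-1)(g-1)=\sum_{x\in S}n_{x}.
\]
In particular $\deg L>0$, and $L$ is not preserved by the connection. Thus the map $L\to (E_{\fY}/L)\otimes \Omega^{1}$ is non-zero, which gives $\deg L\leq g-1$. Comparing the two formulas, we get $m_{x}=0$ for every $x\in S$.

\emph{Step 2: we can arrange that $m_{i}=0$ for all $i$.}
Consider a chart $V=V_{i}$ lying over $U$. Write $\cH=\cH_{i}$, $m=m_{i}$, $T=T(\cH)$, and $\fY_{V}=\Spf(R)$. After a connected finite \'{e}tale base change, $\cH[p^{m}]$ is an extension of $\bZ/p^{m}$ by $\mu_{p^{m}}$. Its splittings are the sections of a $\mu_{p^{m}}$-torsor $\Sigma$ over $R$.

Let $V'$ be a connected component of the fiber product of $V$ with a chart having a point above $S$. By Step 1, over $V'$ there is a lift $\cH'$ of $G$ and a quasi-isogeny $\cH\to \cH'$ lifting $\Ver^{m}$. The lattice $T'\coloneqq T(\cH')$ satisfies $T'^{0}=T^{0}$ and $T'^{\et}=p^{-m}T^{\et}$. As in the proof of Lemma \ref{ordinary lattices}, the lattice $T$ differs from $\{v\in T'\mid \bar{v}\in T^{\et}\}$ by a homomorphism $T^{\et}\to \bV^{0}/T^{0}$ of finite order.

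We adjoin finitely many roots of unity to $K$, including $\mu_{p^{m}}$, and replace $V'$ with a finite \'{e}tale cover. Then this homomorphism extends to some $\zeta\colon T'^{\et}\to \bV^{0}/T^{0}$. The lattice $T'_{\zeta}$ contains $T$, and $T'_{\zeta}/T$ splits $\cH[p^{m}]$ on the generic fiber over $V'$.

Now $\Sigma[1/p]$ is a $\bZ/p^{m}$-torsor over $R[1/p]$ that becomes trivial on the generic fiber of a non-empty formal scheme \'{e}tale over $\Spf(R)$. Let $R_{1}$ be the normalization of $R$ in $\Sigma[1/p]$. It is unramified at one prime above $(\pi)$, hence at all of them, since the covering is Galois. By purity of the branch locus for the regular ring $R$, the algebra $R_{1}$ is finite \'{e}tale over $R$. The finite $R$-scheme $\Sigma$ has an $R_{1}$-point, because $R_{1}$ is normal.

Over $R_{1}$, we therefore have an \'{e}tale subgroup $C\subset \cH[p^{m}]$ mapping isomorphically onto $\cH^{\et}[p^{m}]$. Its special fiber is $\Ker(\Ver^{m})$, since splittings over a reduced scheme of characteristic $p$ are unique. We replace the chart with the connected components of $\Spf(R_{1})$ and $\cH$ with $\cH/C$, which lifts $G$.

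\emph{Step 3: conclusion.}
By Lemma \ref{versality}, there are isomorphisms $\phi_{i}\colon \fY_{V_{i}}\isom (\fX_{\cO_{K}})_{V_{i}}$ with $\phi_{i}^{*}\cG\cong \cH_{i}$. They carry $\Fil'$ to $\Fil$. By Corollary \ref{isogenous lifts}, on each overlap we have $\cH_{i'}\cong \cH_{i}^{\zeta_{ii'}}$ for a unique section $\zeta_{ii'}$ of $\cA_{\cO_{K}}$. These sections form a cocycle by Lemma \ref{additivity}, and $\phi_{i'}=\sigma_{\zeta_{ii'}}\circ \phi_{i}$ by Lemma \ref{versality}. Since $D=\emptyset$, the corresponding torsor has class $s(\gamma)$ for a torsion point $\gamma\in \bT(\cO_{K})$. Hence $(\fY,\Fil')\cong (\fX_{\gamma},\Fil_{\gamma})$.
\end{proof}

\appendix

\section{Modular curves}

\begin{prop}\label{modular curves}
Let $N\geq 5$ be prime to $p$. The first log crystalline cohomology of the universal generalized elliptic curve over $X_{1}(N)$, with its Hodge filtration, is Fuchsian. The number $\rho$ is the number of eigenvalues of $T_{p}$ on $S_{4}(\Gamma_{1}(N))$ that are $p$-adic units, counted with multiplicity. For every $p$, there is an $N$ with $\rho>0$.
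\end{prop}

\begin{proof}
We use the model classifying embeddings of $\mu_{N}$, and refer to \cite{gro} for the basic properties of modular curves and modular forms modulo $p$. The Kodaira--Spencer map is an isomorphism $\omega^{2}\cong \Omega^{1}(\log D)$, and $S$ is finite and non-empty. The formal group of the universal curve is of multiplicative type on $X\setminus S$, including the cusps. By the Weil pairing, $\Lambda$ is the square of its cocharacter group. This verifies Definition \ref{def of fuchsian}.

The Serre dual of $H^{1}(X,T_{X}(-D))$ is
\[
H^{0}(X,\omega^{2}\otimes \Omega^{1}_{X})=S_{4}(\Gamma_{1}(N),\bZ)\otimes k.
\]
On $X\setminus S$, the adjoint of $\Phi$ is the Cartier operator of $\Lambda^{\vee}\otimes \Omega^{1}$. At the cusp $\infty$, the sheaf $\Lambda^{\vee}$ is generated by the square of the canonical differential of the Tate curve. So the adjoint acts on $q$-expansions by
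\[
\sum a_{n}q^{n}\,\frac{dq}{q}\longmapsto \sum a_{pn}^{1/p}q^{n}\,\frac{dq}{q}.
\]
On forms with coefficients in $\bF_{p}$, this is $T_{p}$ modulo $p$. The formula for $\rho$ follows.

Finally, choose an imaginary quadratic field in which $p=\mathfrak{p}\bar{\mathfrak{p}}$ splits, and a Hecke character $\psi$ of infinity type $(3,0)$ with conductor prime to $p$. Its theta series is a cuspidal eigenform of weight $4$ and level prime to $p$. Its $T_{p}$-eigenvalue is $\psi(\mathfrak{p})+\psi(\bar{\mathfrak{p}})$. One of the two terms has valuation $0$ and the other has valuation $3$, so this eigenvalue is a unit.
\end{proof}

\begin{rem}
The curve $X_{1}(5)$ is a projective line with four cusps, and $S_{4}(\Gamma_{1}(5))$ is spanned by
\[
\eta(z)^{4}\eta(5z)^{4}=q-4q^{2}+2q^{3}+8q^{4}-5q^{5}-8q^{6}+6q^{7}+\cdots.
\]
For $p=3$ or $p=7$, for instance, $\tau$ is therefore an isomorphism $\widehat{\bG}_{m}\isom \Def(X,D)$. Each $p$-power root of unity gives a different cross-ratio, together with a second-order differential equation with singularities at the four points. All these equations define the same $F$-isocrystal, and only the Picard--Fuchs equation is associated with a $\bZ_{p}$-local system.
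\end{rem}

\end{document}
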